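# Explicit test functions for arithmetic transfer: the ramified quadratic case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, $p\ne2$. We show that a fixed unipotent translate of a spherical Hecke function on $\mathrm{GL}_n(F)\times\mathrm{GL}_{n+1}(F)$ satisfies the Jacquet–Rallis fundamental lemma. We prove an arithmetic fundamental lemma for these functions in every dimension, allowing any Hecke operator on the group of even rank and atomic ones on the group of odd rank. This gives explicit test functions for six of the eight families of arithmetic transfer conjectures of Luo–Rapoport–Zhang. A correction term remains only for one vertex type in one family.

## 1. Introduction

In the relative trace formula approach to the arithmetic Gan–Gross–Prasad conjecture [Z12], each nonsplit finite place contributes an identity between an intersection number on a Rapoport–Zink (RZ) space and the derivative of an orbital integral. In the unramified situation this is the arithmetic fundamental lemma (AFL), proved in [Z21, MZ, ZZ], whose test function is the unit of the Hecke algebra. A version for the spherical Hecke algebra was conjectured in [LiRZ].

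When $F/F_0$ is ramified, the orbital integrals of the unit function vanish. The arithmetic transfer (AT) conjectures of [RSZ1, RSZ2], and their extension to vertex levels by Luo, Rapoport and Zhang [LRZ, Conj. 1.1.1], predict only that a suitable test function exists. They are proved for $n=1$ in [LRZ, Thm. 1.3.1], and in one case with $n=2$ in [RSZ1]. These proofs use germ expansions and do not exhibit the function. Here we write the function down and prove the identity for all $n$, all $F_0$ and all odd $p$.

### 1.1. The test function

Let $N=2m$ be the even and $N'$ the odd one of the integers $n,n+1$. Let $W_i=W_i^\flat\oplus Fe$, $i=0,1$, be the two hermitian spaces of dimension $n+1$, with $e$ of a given unit length. We number them so that the $N$-dimensional member of $\{W_0^\flat,W_0\}$ is split.

Write $G_{W_0}=\mathrm U_N\times\mathrm U_{N'}$. Let $K_N$ and $K_{N'}$ be the stabilizers of a $\pi$-modular and an almost $\pi$-modular lattice, placed as in the first two rows of the table in [LRZ, §1.2]. Let $K_r^\circ\subset K_r$ be the parahoric subgroup. Thus $K_N^\circ=K_N$ and $K_{N'}=\pm K_{N'}^\circ$.

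Put $\mathcal H_r=\mathcal H(\mathrm U_r,K_r^\circ)$ and $\mathcal H'_r=\mathcal H(\mathrm{GL}_r(F),\mathrm{GL}_r(O_F))$. Base change $\mathrm{BC}\colon\mathcal H'_r\to\mathcal H_r$ is surjective. On Satake transforms it is the substitution of $(X_1,X_1^{-1},X_2,X_2^{-1},\dots)$ for $r=N$, and of $(X_1,X_1^{-1},\dots,\epsilon)$ for $r=N'$. Here $\epsilon$ is the transform of $\mathbf 1_{-K_{N'}^\circ}$.

For $0\le j\le N'$, let $T'_j\in\mathcal H'_{N'}$ be the characteristic function of the double coset of $\mathrm{diag}(\pi^{(j)},1^{(N'-j)})$. By the triangularity of the Satake transform, BC maps the span of the $T_j'$ isomorphically onto the space of functions supported on the $g$ for which $\Lambda+g\Lambda$ is a vertex lattice, where $\Lambda$ is the lattice fixed by $K_{N'}$. We say that the elements of both spaces are *of atomic type*. For example, $\mathbf 1_{K_{N'}}=\mathrm{BC}(T'_0+T'_{N'})$.

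Let $y\in\mathrm{GL}_N(F)$ be block diagonal with $m$ blocks $\left(\begin{smallmatrix}1&2/\pi\\0&1\end{smallmatrix}\right)$. For $f'\in\mathcal H'_N$ and $\phi'\in\mathcal H'_{N'}$, define
$$\varphi'_{f',\phi'}(x_N,x_{N'})=\prod_{i=0}^{m-1}(q^N-q^i)\cdot f'(x_Ny)\,\phi'(x_{N'}).\tag{1.1.1}$$

### 1.2. The fundamental lemmas

Orbital integrals are those of [LRZ, §2], with $\eta$ on the factor of even rank. The groups $\mathrm{GL}_n(O_F)$, $\mathrm{GL}_r(O_{F_0})$ and $K_n^\circ$ have volume one, and the transfer factor is normalized in (2.3.1). Put $f=\mathrm{BC}(f')$ and $\phi=\mathrm{BC}(\phi')$.

**Theorem 1.2.1.** *For all $f'$ and $\phi'$, the function $\varphi'_{f',\phi'}$ has transfer $(f\otimes\phi,0)$.*

Let $\mathcal X=\mathcal N_N^{[N]}\times\mathcal N_{N'}^{[N'-1]}$ be the product of the two exotic smooth RZ spaces, and let $\Delta\subset\mathcal X$ be the cycle of [RSZ1, RSZ2]. Suppose that $\phi$ is bi-$K_{N'}$-invariant. Each double coset defines a Hecke correspondence on the generic fiber of $\mathcal X$. Let $\mathbb T_{f\otimes\phi}$ be the sum of the structure sheaves of their Zariski closures, with coefficients given by $f\otimes\phi$.

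**Theorem 1.2.2.** *Let $f'$ be arbitrary, and let $\phi'$ be of atomic type with $\phi$ bi-$K_{N'}$-invariant. If $\gamma\in G'(F_0)_{\rm rs}$ matches $g\in G_{W_1}(F_0)_{\rm rs}$, then*
$$\chi\big(\mathcal X\times\mathcal X,\ \mathcal O_{\Delta\times g\Delta}\otimes^{\mathbb L}\mathbb T_{f\otimes\phi}\big)\log q=-\partial\mathrm{Orb}(\gamma,\varphi'_{f',\phi'}).$$

### 1.3. Summary of cases

As in [LRZ], the Hecke function $\varphi^{[r,t]}$ counts the vertex lattices of type $t$ containing two given ones of type $r$. We number the rows as in [LRZ, §1.2].

| Row | Type | $f$ | $\phi$ |
|---|---|---|---|
| 1 | $(n,n)$ | $\mathbf 1_{K_n}$ | $\mathbf 1_{K_{n+1}}$ |
| 2 | $(n-1,n+1)$ | $\mathbf 1_{K_{n+1}}$ | $\mathbf 1_{K_n}$ |
| 3 | $(n,t)$ | $\mathbf 1_{K_n}$ | $\varphi_{n+1}^{[n,t]}$ |
| 5 | $(n-1,t)$, $\mathcal Y$-divisor | $\varphi_{n+1}^{[n+1,t]}$ | $\mathbf 1_{K_n}$ |
| 6 | $(t,n)$, small correspondence | $\varphi_n^{[n,t]}$ | $\mathbf 1_{K_{n+1}}$ |
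| 8 | $(t,n+1)$ | $\mathbf 1_{K_{n+1}}$ | $\varphi_n^{[n-1,t]}$ |

**Theorem 1.3.1.** *Take any of these rows, with any $n$ and $t$, and let $\mathcal Z_n^{[t]}$ and $\varphi$ be its cycle and test function in [LRZ]. Let $f'$ be any preimage of $f$, and let $\phi'$ be the preimage of atomic type of $\phi$. Then $\varphi'_{f',\phi'}$ has transfer $(\varphi,0)$, and*
$$\big\langle\mathcal Z_n^{[t]},g\mathcal Z_n^{[t]}\big\rangle\log q=-\partial\mathrm{Orb}(\gamma,\varphi'_{f',\phi'})$$
*for all matching $\gamma$ and $g$, except in row 5 with $t=0$. There the two sides differ by the orbital integral of a function in $C_c^\infty(G_{W_1})$. In particular, [LRZ, Conj. 1.1.1(i)] holds for these six rows in all dimensions.*

The proof also gives the flatness conjecture [LRZ, Conj. 9.6.1]. We do not treat rows 4 and 7, whose test functions are in general not spherical on $\mathrm U_N$. We do not address part (ii) of [LRZ, Conj. 1.1.1].

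### 1.4. Background on the proof

We pass to the semi-Lie setting by the relative Cayley transform of [Z21]. The difference of the two sides is then invariant under $\mathrm{SL}_2(O_{F_0})$ in the Weil representation and under certain quasi-reflections. Theorem 3.2.1 shows that such a function vanishes on the nonsplit space.

The use of the Weil representation follows Beuzart-Plessis [BP2], and rank one perturbations appear in a similar role in [AGRS]. The pair of Fourier dual identities in §7 is modelled on [ZZ]. The unramified analogue of Theorem 1.2.1 is due to Leslie [Le].

For vertical curves, the required invariance is the local modularity of Li–Zhang [LZ] and Li–Liu [LL]. For horizontal curves we prove a closed formula for the multiplicity of a special divisor at a CM point (Theorem 5.2.1), extending Gross's formula [Gr].

### 1.5. Notation

Write $O=O_F$ and $O_0=O_{F_0}$, with residue field $k$ of order $q$. We have $\pi^2=\pi_0$ and $v(\pi)=1$. Hermitian forms are denoted by $h$, and $h(u)=h(u,u)$. Fourier transforms $\mathcal F$ and self-dual measures refer to $\psi\circ\mathrm{tr}_{F/F_0}\circ h$, with $\psi$ unramified.

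Put $L^\#=\{x: h(x,L)\subset\pi^{-1}O\}$. We call $L$ *integral* if $L\subset L^\#$, and *self-dual* if $L=L^\#$. The latter means that $\pi L$ is $\pi$-modular, so self-dual lattices exist only in the split space.

## 2. Lattice models

### 2.1. Triples

A *triple* consists of an $N$-dimensional hermitian space $V$, an element $g\in\mathrm U(V)$, and a cyclic vector $u$ for $g$. It has two anti-unitary involutions,
$$\sigma(a(g)u)=\bar a(g^{-1})u,\qquad\tau=g\sigma,$$
and a $\tau$-fixed element
$$\delta(g,u)=\bigwedge_{i=1}^m\big(g^{1-i}u\wedge\pi g^iu\big)\in\det V .$$

A *quasi-reflection* is a unitary map $r$ which is the identity on $u^\perp$. For $\lambda\in F_0$ we have the quasi-reflection
$$r_\lambda(x)=x-\frac{2\pi\lambda}{1+\pi\lambda h(u)}\,h(x,u)\,u .$$
For $e$ of unit length, $r_e$ denotes the reflection with $r_ee=-e$.

If $z=\det r$, the triple $(gr,u)$ has involutions $z\sigma r$ and $z\tau$, and
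$$\delta(gr,u)=z^m\delta(g,u).\tag{2.1.1}$$
This follows from $\delta=\pm\pi^m\det(g)^{1-m}\,u\wedge gu\wedge\dots\wedge g^{N-1}u$.

### 2.2. Lattice counts

A lattice $\Lambda$ has *$\sigma$-index $j$* if $\sigma\Lambda=\Lambda$ and the $(-1)$-eigenspace on $\Lambda/\pi\Lambda$ has dimension $j$. Equivalently, $\Lambda=\Lambda_0\oplus\pi\Lambda_1$ for $O_0$-lattices $\pi_0\Lambda_1\subset\Lambda_0\subset\Lambda_1$ in $V^\sigma$ with $[\Lambda_1:\Lambda_0]=q^j$.

A lattice $\Lambda'$ is *$\tau$-adapted* if it has a basis $(x_i,\pi\tau x_i)_{1\le i\le m}$. Put $o(\Lambda')=\bigwedge_i(x_i\wedge\pi\tau x_i)\in(\det V)^\tau$. A change of such bases is block triangular modulo $\pi$, with two equal diagonal blocks. Hence $o(\Lambda')$ is well defined up to squares in $O_0^\times$.

We view Hecke functions as functions of pairs of lattices, and set
$$\beta(\Lambda)=\sum_{\Lambda'\ \tau\text{-adapted}}f'(\Lambda,\Lambda')\,\eta\big(o(\Lambda')/\delta(g,u)\big).$$
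Summing over lattices of $\sigma$-index $j$, define
$$A_j(g,u,s)=\sum_{u\in\Lambda,\ h(\Lambda,u)\subset O}\beta(\Lambda)\,\mathrm{vol}(\Lambda)^s,\qquad B_j(g,u,s)=\sum_{\pi u\in\Lambda,\ h(\Lambda,\pi u)\subset O}\beta(\Lambda)\,\mathrm{vol}(\Lambda)^s .$$
Then $A_0=B_0$, and we put $A_{-1}=0$. If $s$ is omitted it is zero, and $\partial$ denotes the derivative at $s=0$.

**Lemma 2.2.1.** *(i) $A_j$ is supported on $h(u)\in O_0$, where it is invariant under $g\mapsto gr_\lambda$ for $\lambda\in O_0$. The same holds for $B_j$ with $h(u)\in\pi_0^{-1}O_0$ and $\lambda\in\pi_0O_0$.*

*(ii) If $e=\pi u$ has unit length, then $B_j(g,u,s)=A_{j-1}(gr_e,e,s)$.*

*Proof.* (i) On a lattice satisfying the two conditions involving $u$, both $r_\lambda$ and $z$ are congruent to $1$ modulo $\pi$. So the condition on the index is unchanged. Replacing $\tau$ by $z\tau$ preserves adapted lattices and multiplies $o$ by $z^m$. Now apply (2.1.1).

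(ii) Both sums run over lattices $\Lambda^\flat\oplus Oe$ with $\Lambda^\flat\subset e^\perp$. The triple $(gr_e,e)$ has involutions $\sigma r_e$ and $\tau$, and $\sigma e=-e$. Finally $\delta(gr_e,e)=(-\pi_0)^m\delta(g,u)$, and $\eta(-\pi_0)=1$. ∎

On the split space, a *kernel* is a $\mathrm U(V)$-invariant function $\Phi(L,L',u)$ of two self-dual lattices and a vector. It must be Schwartz in $u$ and supported on finitely many relative positions. Put
$$\mathrm O(g,u;\Phi)=\sum_L\Phi(L,g^{-1}L,u),$$
extended by zero to nonsplit triples. We write $\Phi*f$ for convolution in the variable $L'$, and $\Phi^r(L,L',u)=\Phi(L,r^{-1}L',u)$ for a quasi-reflection $r$. Note that $(\Phi*f)^r=\Phi^r*f$. Let $\Phi_0$ be the characteristic function of $\{u\in L=L'\}$.

### 2.3. Orbital integrals

Let $\gamma=(\gamma_1,\gamma_2)$ be regular semisimple. Let $c$ be conjugation on $F^{n+1}$, and let $e$ be the last basis vector. Put $\tilde\sigma=\gamma_1c\gamma_1^{-1}$, $\tilde\tau=\gamma_2c\gamma_2^{-1}$ and $\tilde g=\tilde\tau\tilde\sigma$. Matching identifies $F^{n+1}$ with one of the $W_i$, so that $\gamma$ matches $(1,\tilde g)$. We use the transfer factor
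$$\omega(\gamma)=\begin{cases}\eta\big(\delta(\tilde g,e)/\det\gamma_2\big),&n\text{ odd},\\ \eta\big(\tilde\delta/\det\gamma_1\big),\quad\tilde\delta=\bigwedge_{i=1}^m(\tilde g^ie\wedge\pi\tilde g^{-i}e)\wedge e,&n\text{ even}.\end{cases}\tag{2.3.1}$$
With $x=\gamma_1^{-1}\gamma_2$, this is a constant multiple of the usual factor $\tilde\eta\big(\det(x)^{-n}\det((x\bar x^{-1})^ie)_{0\le i\le n}\big)$.

The lattice $yO^N$ is $c$-adapted, and $o(yO^N)$ is a square. The group $\mathrm{GL}_N(F_0)$ acts transitively on $c$-adapted lattices. After reordering coordinates, the stabilizer consists of the elements of $\mathrm{GL}_N(O_0)$ which reduce to $\left(\begin{smallmatrix}a&*\\0&a\end{smallmatrix}\right)$. Its index is the constant in (1.1.1).

Integration over $\mathrm{GL}_N(F_0)$, together with $\omega$, therefore produces the signed sum over adapted lattices. Integration of $T_j'$ over $\mathrm{GL}_{N'}(F_0)$ produces the condition that the lattice of rank $N'$ has index $j$. The remaining integral is a sum over lattices $\Lambda^\flat\subset F^n$, the lattice of rank $n+1$ being $\Lambda^\flat\oplus Oe$. For $n$ odd this gives
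$$\mathrm{Orb}(\gamma,\varphi'_{f',T_j'},s)=C^sA_j(\tilde g,e,s)\tag{2.3.2}$$
for some $C>0$.

Still for $n$ odd, the self-dual lattices containing $e$ form the set $\mathrm U_n/K_n^\circ$ [LRZ, §9.7]. So $\phi\in\mathcal H_n$ is the same as an invariant function $\Phi(L,L',e)$ supported on $e\in L\cap L'$, and
$$\mathrm{Orb}((1,\tilde g),f\otimes\phi)=\mathrm O(\tilde g,e;\Phi*f).\tag{2.3.3}$$

### 2.4. The case of even $n$

Put $V=W^\flat$, and write $\tilde ge=de+b$ with $b\in V$. Replacing $\gamma_2$ by $\pi\gamma_2$ changes $\tilde g$ to $-\tilde g$ and $j$ to $N'-j$, and it preserves $\omega$. Also $\mathrm{BC}(T'_{N'-j})=\epsilon\,\mathrm{BC}(T'_j)$. So we may assume that $d\notin O$ or $1+d\in O^\times$.

Put $w=e+\tilde ge$ and $r(x)=x-h(x,w)h(e,w)^{-1}w$. Then $r$ is unitary and $re=-\tilde ge$. Define $g\in\mathrm U(V)$ and $u\in V$ by
$$\tilde g=r\circ(g^{-1}\oplus-1),\qquad u=b/(\pi(1+d)).\tag{2.4.1}$$

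Write $\phi(L,\tilde gL')=\phi(a^{-1}\tilde ga')$, where $a,a'\in\mathrm U(V)$ carry the base lattice to $L,L'$. Let $T_i(L,L')$ be the characteristic function of the relative position $(L+L')/L\simeq k^i$.

**Lemma 2.4.1.** *Let $\phi$ be of atomic type. If $d\notin O$, then $\mathrm{Orb}(\gamma,\varphi'_{f',T_j'},s)$ and $\phi(L,\tilde gL')$ vanish. If $1+d\in O^\times$, then:*

*(i) $\mathrm{Orb}(\gamma,\varphi'_{f',T_j'},s)=C^sB_j(g,u,s)$ for some $C>0$.*

*(ii) $\phi(L,\tilde gL')=\Psi_\phi(L,g^{-1}L',u)$, where $\Psi_\phi$ is a linear combination of the kernels $T_i\mathbf 1_{L+L'}$ and $T_i\mathbf 1_{\pi^{-1}(L\cap L')}$, independent of $d$ and $h(e)$. Hence $\mathrm{Orb}((1,\tilde g),f\otimes\phi)=\mathrm O(g,u;\Psi_\phi*f)$. For the unit $\phi$ we have $\Psi_\phi=\Phi_0$.*

*Proof.* The first assertion is immediate.

(i) The involution $\tilde\tau$ interchanges $e$ and $\tilde ge$, so it conjugates $r$ into $r^{-1}$. Thus $\sigma'=r^{-1}\tilde\tau=(g^{-1}\oplus-1)\tilde\sigma$ is an involution. It negates $e$, and it preserves $V$ and the line $Fw=F(e+\pi u)$. Hence it fixes $u$.

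Successively modulo the preceding vectors, $\tilde g^ie\equiv\pi(1+d)g^{1-i}u$ and $\tilde g^{-i}e\equiv-\pi(1+\bar d)g^iu$. Therefore
$$\tilde\delta=\mathrm N(\pi(1+d))^m\,\delta(g,u)\wedge e .$$
So $u$ is cyclic, $\sigma=\sigma'|_V$, $\tau=\tilde\sigma|_V$, and the signs agree with those in $\beta$.

If $\Lambda\oplus Oe$ is $\tilde\tau$-stable, then $\pi u\in\Lambda$ and $h(\Lambda,\pi u)\subset O$. Under these two conditions $Ow$ is an orthogonal summand of $\Lambda\oplus Oe$, on which $r$ acts by a unit congruent to $-1$. Hence $\Lambda\oplus Oe$ has $\tilde\tau$-index $j$ if and only if it has $\sigma'$-index $j+1$. This means that $\Lambda$ has $\sigma$-index $j$.

(ii) Put $\Lambda_L=\pi L\oplus Oe$, and consider the lattices
$$\Lambda_L+r\Lambda_{L'}\quad\text{and}\quad\pi(L+L'+Ou)\oplus Oe.$$
Both contain $w$. If $h$ is $O$-valued on either one, that one is $r$-stable and the two coincide. This happens exactly when $T_i(L,L')=1$ for some $i$ and $\pi u\in L\cap L'$.

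The colength of $\Lambda_L$ is then $i$ if $u\in L+L'$, and $i+1$ otherwise. The determinant of the group element is congruent to $(-1)^i$, because $\det r\equiv-1$. The colength and the determinant determine the $K^\circ_{N'}$-double coset. ∎

Every triple with $h(u)\in\pi_0^{-1}O_0$ arises from (2.4.1) with $1+d\in O^\times$. Indeed, choose $h(e)$ so that $h(e+\pi u)$ is a unit, and let $r$ be the reflection in $e+\pi u$.

## 3. The Weil representation and a vanishing theorem

### 3.1. Functions on a stable class

Fix a separable characteristic polynomial. Put $E=F[g]$, and let $E_0=\prod_iE_{0,i}$ be the algebra fixed by the adjoint involution. Put $E_i=E_{0,i}\otimes_{F_0}F$, and let $q_i=q^{f_i}$ be the residue cardinality of $E_{0,i}$. We also write $\eta=\prod\eta_i$ for $\eta\circ\mathrm N_{E_0/F_0}$. The triples with this polynomial are parametrized by $\xi\in E_0^\times$, through $h(au,u)=\mathrm{tr}_{E/F}(a\xi)$.

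The group $\mathrm{SL}_2(E_0)$ acts unitarily on $L^2(E_0)$ through the Kirillov models of the principal series $\pi(1,\eta_i)$. The upper unipotent $\mathsf n(b)$ multiplies by $\psi(\mathrm{tr}\,b\xi)$. The element $\mathrm{diag}(a,a^{-1})$ sends $D(\xi)$ to $\eta(a)|a|D(a^2\xi)$. Write $\mathsf n^-$ for the lower unipotent and $\mathsf w$ for the Weyl element.

We use the following facts from [JL, §§1, 3, 4]. The action preserves the decomposition by norm classes of $\xi$. Orbital integrals for the norm one torus of $E$ intertwine the Weil representation on $\mathcal S(V)$ with this action. There $\mathsf w$ acts by $\mathcal F$ if $V$ is split and by $-\mathcal F$ otherwise. The Weil representation on $\mathcal S(E_0^2)$ is likewise intertwined with it by $W_0$, where
$$W_s(\xi;\alpha)=\int_{E_0^\times}\alpha(t,\xi/t)\,\eta(t)\,|\xi/t^2|^s\,d^\times t .$$
Unit groups always have volume one.

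**Lemma 3.1.1.** *(i) Let $\varepsilon\in E_0$ be idempotent and $b\in\varepsilon E_0$ non-integral. No nonzero vector is fixed by both $\mathsf n(b)$ and $\mathsf n^-(\varepsilon)$.*

*(ii) If $E_{0,i}/F_0$ is unramified, no nonzero vector is fixed by $\mathrm{SL}_2(O_{E_{0,i}})$.*

*Proof.* In (i), the product $\mathsf n(b)\mathsf n^-(\varepsilon)$ has non-integral trace, so its powers are unbounded. But the matrix coefficients of this tempered representation vanish at infinity. In (ii), the inducing character $\eta_i$ is ramified. ∎

Define bounded operators on $L^2(E_0)$ by
$$(H_iD)(\xi)=\int_{t\in E_{0,i}^\times,\ \eta_i(t)=-1}D(t\xi)\min(1,|t|)\,d^\times t,\qquad\mathsf H=2\sum_if_iH_i .$$

**Lemma 3.1.2.** *We have $\mathsf wA_j=q^{-j}B_j$ and*
$$q^{-j}\partial B_j-\mathsf w\,\partial A_j=-\log q\cdot\mathsf H(q^{-j}B_j).$$

*Proof.* Identify $V^\sigma$ with $E_0$. The lattices with $\beta(\Lambda)\neq0$ are stable under a fixed order, so they form finitely many $E_0^\times$-orbits. The orbit of $\Lambda_0\oplus\pi\Lambda_1$ contributes $cC^sW_s(\alpha)$ to $A_j$, where $\alpha=\mathbf 1_{\Lambda_0}\otimes\mathbf 1_{\Lambda_1^\perp}$ and $\perp$ is the trace dual. It contributes $cC^sW_s(\mathsf w\alpha)$ to $q^{-j}B_j$. It thus suffices to prove, for a single factor $E_{0,i}$,
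$$\partial W(\mathsf w\alpha)-\mathsf w\,\partial W(\alpha)=-2\log q_i\cdot H_iW_0(\mathsf w\alpha).$$

The Mellin transform of $W_s(\alpha)$ at $\chi$ is Tate's integral of $\alpha$ at $(\chi\eta|\cdot|^{-s},\chi|\cdot|^s)$. The transform of $W_s(\mathsf w\alpha)$ at $\chi'=\chi^{-1}\eta|\cdot|$ is this integral times $\pm\gamma(\chi\eta|\cdot|^{-s})\gamma(\chi|\cdot|^s)$.

For $\mathrm{Re}\,\chi=\frac12$, put $\mathfrak k(\chi)=\int\min(1,|t|)\chi(t)^{-1}d^\times t$. The formula for Tate's $\gamma$-factor gives
$$(\gamma'/\gamma)(\chi)=\log q_i\,\big(\mathfrak k(\chi)-d_i-\max(1,\mathrm{cond}\,\chi)\big),$$
where $d_i$ is the exponent of the different. Since $\eta_i$ is tame, the logarithmic derivative of the product of $\gamma$-factors is $\log q_i\,(\mathfrak k(\chi)-\mathfrak k(\chi\eta))$.

On the other hand $\mathfrak k(\chi^{-1}|\cdot|)=\mathfrak k(\chi)$. So $H_i$ multiplies the Mellin transform at $\chi'$ by $\frac12(\mathfrak k(\chi\eta)-\mathfrak k(\chi))$. ∎

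### 3.2. The vanishing theorem

**Theorem 3.2.1.** *Let $D\neq0$ be a function on isomorphism classes of triples. Assume:*

*(a) The characteristic polynomials on its support are bounded.*

*(b) $D$ is supported on $h(u)\in O_0$, where it is invariant under $g\mapsto gr_\lambda$ for $\lambda\in O_0$.*

*(c) For each separable characteristic polynomial, $D$ is a locally constant function of $\xi\in E_0^\times$ which lies in $L^2(E_0)$ and is fixed by $\mathrm{SL}_2(O_0)$.*

*Then the support contains a triple for which $O[g]u_0$ is self-dual in $V_0$. Here $V_0$ is the summand on which $g$ has unit eigenvalues, and $u_0$ is the component of $u$ in it. In particular, the support contains a split triple.*

*Proof.* The last assertion follows from the first, since $V_0^\perp$ is hyperbolic.

Write the characteristic polynomial as $T^mP(T)/P_m$, where $P=\sum_{|j|\le m}P_jT^j$ and $P_{-j}=\bar P_j$. Define a Laurent polynomial $Q$ of the same shape by
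$$Q/P=\pi\,h\big((T+g)(T-g)^{-1}u,u\big).$$
It is coprime to $P$, because $u$ is cyclic. For separable $P$, taking residues gives
$$Q(g)=2\pi\,gP'(g)\,\xi.\tag{3.2.1}$$
The formula for the inverse of a rank one perturbation shows that $g\mapsto gr_\lambda$ acts by the *move*
$$(P,Q)\longmapsto\big(P+\lambda Q,\ Q+\lambda\pi_0h(u)^2P\big).$$
Every residue class contains a $\lambda$ for which $P+\lambda Q$ is separable.

*Step 1.* Let $v(P)$ be the Gauss valuation. Consider the points of the support at which $v(P_m)-v(P)$ is maximal; they exist by (a). Since $Q_m=\pi h(u)P_m$, moves preserve $v(P_m)$. Hence $v(Q)\ge v(P)$ at these points.

Let $\bar P,\bar Q\in k[T^{\pm1}]$ be the reductions of $\pi^{-v(P)}P$ and $\pi^{-v(P)}Q$. Choose such a point for which $\mathfrak d=\gcd(\bar P,\bar Q)$ has minimal degree. The trace dual of $O[g|_{V_0}]$ is generated by $\pi^{v(P)}P'(g)^{-1}$. So if $\mathfrak d=1$, then (3.2.1) says that $O[g]u_0$ is self-dual.

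Suppose that a prime $\mathfrak p$ divides $\mathfrak d$. Call a point of the support *good* if $P$ is separable, $v(P_m)-v(P)$ is maximal, the gcd is $\mathfrak d$, and $\mathrm{ord}_{\mathfrak p}\bar P=\mathrm{ord}_{\mathfrak p}\mathfrak d$. A suitable move produces a good point.

At a good point, let $E'$ be the factor of $E$ whose eigenvalues reduce to roots of $\mathfrak p$ or to their inverses. Let $g',\xi'$ be the components in $E'$, and put $R=O[g']$, with trace dual $R^\vee$. By (3.2.1), $\xi'\in\pi^{-1}R^\vee$ on the whole support over $P$. Since $\pi^{-1}O\cap F_0=O_0$, the function $D$ is fixed by $\mathsf n(1_{E'})$. By (c) it is then fixed by $\mathsf n^-(1_{E'})$.

Multiply $D$ by the characteristic function of a small neighborhood of the other components of $\xi$. The result $D'\ne0$ is still fixed by $\mathsf n^-(1_{E'})$. On its support the gcd is unchanged at the other primes, and its order at $\mathfrak p$ is at most $\mathrm{ord}_{\mathfrak p}\mathfrak d$. By minimality, every point of this support is good. Hence $Q(g')\in\pi^{v(P)+1}R$ there, that is, $\xi'\in R^\vee$.

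It follows that $D'$ is fixed by $\mathsf n(b)$ for $b=(g'-g'^{-1})/\pi$. By Lemma 3.1.1(i), $b$ is integral. Thus $\mathfrak p=T\mp1$, and after replacing $g$ by $-g$ we may take $\mathfrak p=T-1$. We have shown:

> At every good point, $g'=(1+\pi Y)/(1-\pi Y)$ with $Y\in E_0'$ integral.

*Step 2.* Use the coordinate $T=(1+\pi x)/(1-\pi x)$. Let $P_1\in O_0[x]$ be the characteristic polynomial of $Y$. Its degree is $\ell=\mathrm{ord}_{\mathfrak p}\mathfrak d$. On $|x|<|\pi|^{-1}$ we have
$$\frac QP=\frac{Q_1}{P_1}+\sum_{i\ge0}b_ix^i,\qquad\frac{Q_1}{P_1}=\mathrm{tr}_{E_0'/F_0}\frac{(1-\pi_0Y^2)\xi'}{x-Y},\qquad b_i\in F_0 .$$
The inequality $v(Q)\ge v(P)$ gives $|b_i|\le|\pi|^i$. Moreover $\bar b_0$ is the value of $\bar Q/\bar P$ at $T=1$.

Since $q\geq3$, there is a unit $\lambda$ with $1+\lambda b_0$ a unit and $P+\lambda Q$ separable. The moved point is good. By Step 1, $1+\lambda Q/P$ therefore has neither zeros nor poles on $1<|x|<|\pi|^{-1}$, and it has equally many of each on $|x|\le1$. Its absolute value on the annulus is thus constant, equal to $1$. This gives $Q_1\in O_0[x]$, that is, $\xi'\in O_0[Y]^\vee$.

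By Weierstrass preparation, the move replaces $\bar P_1$ by
$$\bar P_1+\mu\bar Q_1,\qquad\mu=\lambda/(1+\lambda b_0)\in k^\times,\tag{3.2.2}$$
and it multiplies $\bar Q_1$ by a nonzero constant.

Now $D'$ is fixed by $\mathsf n(O_0[Y])$ and $\mathsf n^-(1_{E'})$, which generate $\mathrm{SL}_2(O_0[Y])$. This has two consequences.

- By Lemma 3.1.1(ii), $\bar P_1$ has no simple irreducible factor at any good point.
- By the torus action, we may multiply $\bar Q_1$ by the square of any unit of $k[x]/\bar P_1$. The point stays good, and $\bar b_0$ is unchanged.

*Step 3.* Choose a good point for which $\gcd(\bar P_1,\bar Q_1)$ has minimal degree. Suppose that a prime $\mathfrak q$ divides this gcd. After applying (3.2.2) if necessary, $\mathfrak q$ has the same order in $\bar P_1$ as in the gcd.

Let $\varepsilon\in O_0[Y]$ be the idempotent of $\mathfrak q$, and truncate $D'$ in all the other components. As in Step 1, minimality forces $\varepsilon\xi'\in\pi_0O_0[Y]^\vee$ on the support. The truncation is therefore fixed by $\mathsf n(\varepsilon/\pi_0)$ and $\mathsf n^-(\varepsilon)$, contrary to Lemma 3.1.1(i). So $\bar P_1$ and $\bar Q_1$ are coprime.

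Let $S$ be the radical of $\bar P_1$; then $\deg S\le\ell/2$. Every element of $k[x]/\bar P_1$ congruent to $1$ modulo $S$ is a square. By Step 2, every monic polynomial of degree $\ell$ congruent to $\mu\bar Q_1$ modulo $S$ occurs as $\bar P_1$ at a good point. So none of these $q^{\ell-\deg S}$ polynomials has a simple factor.

Let $\mathfrak q\nmid S$ be irreducible of least degree $a$. If $2a\le\ell-\deg S$, one of our polynomials is congruent to $\mathfrak q$ modulo $\mathfrak q^2$, a contradiction. If $a\ge2$, then $\deg S\ge q^{a-1}$. Hence only two cases remain.

- If $\ell=2$, we have $q$ polynomials, but only $q-1$ monic squares are prime to $S$.
- If $q=3$, $\ell=6$ and $S=x^3-x$, we have $27$ polynomials. Each must be the cube of one of $3$ irreducible quadratics or the square of one of $8$ irreducible cubics.

Both cases are impossible. ∎

## 4. Proof of Theorem 1.2.1

### 4.1. The unit element

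Let $f'$ be the unit, and put $D=A_0-\mathrm O(\Phi_0)$. Suppose that $\Lambda$ contributes to $A_0$. Then $\Lambda^+=\Lambda+\tau\Lambda$ lies between $\Lambda$ and $\pi^{-1}\Lambda$, so it is stable under $\sigma$ as well as $\tau$. Thus $g$ is integral, and
$$O[g]u\subset\Lambda^+\subset(O[g]u)^\# .$$
By Lemmas 2.2.1 and 3.1.2, $D$ satisfies conditions (a)–(c) of Theorem 3.2.1. To prove $D=0$, it is therefore enough to treat the case where $L=O[g]u$ is self-dual.

In that case $\mathrm O(\Phi_0)=1$ and $\Lambda^+=L$. The lattice $\Lambda$ must be the preimage of the $\sigma$-fixed part of $L/\pi L$. This lattice does contribute. It has the adapted basis given by $x_i=(g+g^{-1})^{i-1}u$, for which $o(\Lambda)=\delta$. Hence $A_0=1$, and $D=0$.

By §§2.3–2.4, Theorem 1.2.1 holds when $f'$ and $\phi'$ are the units. Denote these matching functions by $\varphi'_0$ and $\varphi_0$.

### 4.2. The Hecke algebra

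We use the following theorem of Beuzart-Plessis [BP1, §4.5]. Functions $\varphi'$ on $G'$ and $\varphi$ on $G_W$ match if and only if
$$I_{\mathrm{BC}(\Pi)}(\varphi')=\kappa(\Pi)J_\Pi(\varphi)$$
for all tempered distinguished representations $\Pi$ of $G_W$. Here $I$ and $J$ are the local relative characters, and $\kappa(\Pi)\ne0$ is independent of the functions.

We have $\varphi'_{f',\phi'}=(f'\otimes\phi')*\varphi_0'$ and $f\otimes\phi=(f\otimes\phi)*\varphi_0$. These convolutions multiply $I$ and $J$ by Hecke eigenvalues. If $J_\Pi(\varphi_0)\ne0$, then $\Pi$ is spherical and the two eigenvalues agree. Otherwise both relative characters are zero and remain so. On $G_{W_1}$ the value of $I$ is zero and remains so. This proves Theorem 1.2.1. ∎

**Lemma 4.2.1.** *Let $n$ be odd and $\phi\in\mathcal H_n$. If all regular semisimple orbital integrals of $\mathbf 1_{K_N}\otimes\phi$ vanish, then $\phi=0$.*

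*Proof.* By the theorem just quoted, $\hat\phi(\Pi)J_\Pi(\varphi_0)=0$ for all tempered spherical $\Pi$. The factor $J_\Pi(\varphi_0)$ is continuous in the Satake parameter.

It is not identically zero on either component $\epsilon=\pm1$. Indeed, $\mathbf 1_{K_N}\otimes(\mathbf 1_{K_n^\circ}\pm\mathbf 1_{-K_n^\circ})$ has a nonzero orbital integral, because $\det(g_1^{-1}g_2)$ modulo $\pi$ separates its two summands. So the polynomial $\hat\phi$ vanishes on an open subset of each component. ∎

### 4.3. Matching kernels

For $0\le j\le N+1$, let $\Psi_j$ be the kernel attached to $\mathrm{BC}(T_j')\in\mathcal H_{N+1}$ by Lemma 2.4.1. Put $\Phi_j=q^{-j}\mathcal F\Psi_j$ and $\Phi_{-1}=0$.

**Proposition 4.3.1.** *(i) $\Phi_j$ is supported on $u\in L\cap L'$, and $\Phi_j^{r_\lambda}=\Phi_j$ for $\lambda\in O_0$. Likewise $\Psi_j$ is supported on $\pi u\in L\cap L'$ and is invariant for $\lambda\in\pi_0O_0$.*

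*(ii) $A_j=\mathrm O(\Phi_j*f)$ and $B_j=\mathrm O(\Psi_j*f)$.*

*(iii) Let $e$ have unit length. Then $\Psi_j(L,L',e/\pi)=\Phi_{j-1}(L,r_eL',e)$. For $j\le N-1$, the function $\Phi_j(\cdot,\cdot,e)$ is $\mathrm{BC}(T_j')\in\mathcal H_{N-1}$.*

*Proof.* The kernel $\Phi_j$ is a combination of the $T_i\mathbf 1_{L\cap L'}$ and $T_i\mathbf 1_{\pi(L+L')}$. On the stated supports, $r_\lambda$ preserves $L'$. This gives (i).

The formula for $B_j$ is Theorem 1.2.1 combined with Lemma 2.4.1. Applying $\mathsf w$ gives the formula for $A_j$ when the characteristic polynomial is separable. A move then gives it in general.

In (iii), the two sides of each identity are elements of $\mathcal H_{N-1}$. They have equal orbital integrals, by (ii) together with Lemma 2.2.1(ii) for the first identity and Theorem 1.2.1 for the second. Now apply Lemma 4.2.1. ∎

## 5. Special divisors at CM points

### 5.1. The RZ space

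Put $\mathcal N=\mathcal N_N^{[N]}$, and let $\mathbb V$ be its nonsplit space of special quasi-homomorphisms. We recall the following facts from [RSZ1] and [LL, §2].

**(G1)** $\mathcal N$ is formally smooth of relative dimension $N-1$. For $u\ne0$, $\mathcal Y(u)=\mathcal Z(\pi u)$ is a relative Cartier divisor.

**(G2)** For a lattice $\Lambda\subset\mathbb V$, the intersection $\mathcal Y(\Lambda)=\bigcap_{u\in\Lambda}\mathcal Y(u)$ is a proper scheme. Those with $\pi\Lambda^\#\subset\Lambda\subset\Lambda^\#$ cover $\mathcal N_{\rm red}$ and have dimension $\frac12\dim_k(\Lambda^\#/\Lambda)-1\le m-1$.

**(G3)** For a projective curve $C\subset\mathcal N_{\rm red}$, the function $u\mapsto C\cdot\mathcal Y(u)$ extends to a Schwartz function on which $\mathcal F$ acts by $-1$. This follows from the description of the Tate classes of Bruhat–Tits strata and the computation for one-dimensional strata [LL, §§2.3, 2.6].

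A point $x$ of the generic fiber gives the self-dual lattice $L_x=\pi^{-1}\mathrm{Hom}_O(T\overline{\mathcal E},TX)$ in a split space $V_x$. The period map to the projective space of $\mathbb V$ is étale. Its fiber through $x$ is the set of self-dual lattices in $V_x$.

### 5.2. The formula

Let $\mathbb V=\mathbb V_1\perp V^1$, where $\mathbb V_1$ is a line over a field $E_1\supset F$ stable under the adjoint involution $*$. Let $E_{0,1}$ be the fixed field. Let $V_1$ be the other hermitian $E_1/E_{0,1}$-line. On $\mathbb V_1$ and on $V_1$ put
$$\nu(a)=q_{E_1}^{1/2}/\mathrm{vol}(O_{E_1}a),\qquad\kappa=e(E_1/F)^{-1}\big(q_{E_1}^{1/2}-q_{E_1}^{-1/2}\big)^{-1}.$$
If $\xi(a)\in E_{0,1}$ denotes the length of $a$, then $\nu(a)$ is a constant multiple of $|\xi(a)|^{-1}$. The constant is the same on both lines, and
$$\kappa\,\nu(a)\,da=e(E_1/F)^{-1}d^\times a.\tag{5.2.1}$$

**Theorem 5.2.1.** *Let $x\in\mathcal N(O_K)$, with $K/\breve F$ finite. Assume that its period is an eigenline of $E_1$ in $\mathbb V_1\otimes_FK$. Then $V_x=V_1\perp V^1$. For $u=(u_1,u^1)$ with $u_1\ne0$, the valuation at $x$ of an equation of $\mathcal Y(u)$ is*
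$$\mathrm{val}_x(u)=\kappa\int_{V_1}\mathbf 1_{L_x}(a,u^1)\,\max\big(\min(\nu(u_1),\nu(a))-1,\ 0\big)\,da .$$
*Moreover,*
$$\mathrm{val}_x+\mathcal F\mathrm{val}_x=G_x,\qquad G_x(u)=\kappa\int_{V_1}\mathbf 1_{L_x}(a,u^1)\min(\nu(u_1),\nu(a))\,da .$$

*Proof.* Write $L=L_x$, and let $C$ be a completed algebraic closure of $K$.

*Step 1: Breuil–Kisin modules.* Let $\mathfrak S=W(\bar k)[[\mathsf t]]\to O_K$ send $\mathsf t$ to a uniformizer $\pi_K$, and let $\mathsf E$ generate the kernel. Let $\mathfrak M$ be $\pi^{-1}$ times the module of $O$-linear homomorphisms between the Breuil windows of $\overline{\mathcal E}$ and $X$. Denote its Frobenius by $\varphi$.

By the spin condition, $\mathrm{Lie}\,X\simeq(O\otimes_{O_0}O_K)\oplus(\mathrm{Lie}\,\overline{\mathcal E})^{N-2}$. Hence $\mathfrak M^+=\mathfrak M+\mathfrak S\varphi(\mathfrak M)$ is free, and $\mathfrak M^+/\mathfrak M\simeq O_K$. The lattice $\bar M=\mathfrak M/\mathsf t\mathfrak M$ in $\mathbb V\otimes_{\mathbb Z_p}W(\bar k)$ is self-dual. So $\bar M^+=\mathfrak M^+/\mathsf t\mathfrak M^+$ is not integral.

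By [La, §7], $p$-divisible groups over $O_K/\pi_K^a$ are equivalent to Breuil windows over $\mathfrak S/\mathsf t^a$. Thus $x$ lies on $\mathcal Y(u)$ modulo $\pi_K^a$ if and only if $u\in\bar M$ and $u$ has a lift $\tilde u\in\mathfrak M$ with
$$(1-\varphi)\tilde u\in\mathsf t^a\mathfrak M^+ .\tag{5.2.2}$$

Extend scalars to $A_{\rm inf}$ by $\mathsf t\mapsto[\pi_K^\flat]$, obtaining $M\subset M^+$. Let $\mathsf Y_I$, for $I\subset[0,\infty]$, be the usual annuli in $\mathrm{Spa}\,A_{\rm inf}$, with $p=0$ at radius $0$. Choose $r$ between the radii of the zeros of $\mathsf E$ and $\varphi^{-1}(\mathsf E)$. Then $M=L\otimes\mathcal O$ on $\mathsf Y_{[0,r]}$, and $M=\mathbb V\otimes\mathcal O$ on $\mathsf Y_{[r,\infty]}$ [SW, Lectures 12–14].

Gluing the two ends of $M^+$ on $\mathsf Y_{[r/p,r]}$ gives a bundle $\mathscr E$ on the Fargues–Fontaine curve. It contains both $V_x\otimes\mathcal O$ and $\mathbb V\otimes\mathcal O$ with colength one. By [SW, Lectures 14–15], the sheaf $H^0(\mathscr E)/L$ is the generic fiber of a one-dimensional $p$-divisible group $\mathsf G$ over $O_C$, with universal cover $H^0(\mathscr E)$. Its logarithm is the map to $\mathscr E/(V_x\otimes\mathcal O)$. Let $v_{\mathsf G}$ be the valuation of a coordinate on the identity component, extended by zero.

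*Step 2: $v_{\mathsf G}=G_x$ on $\mathbb V$.* By hypothesis $\mathscr E=\mathscr E_1\oplus(V^1\otimes\mathcal O)$, where $\mathscr E_1$ is a line bundle of degree one on the curve for $E_1$. Write $V_x=V_1'\perp V^1$, and take nonzero $a\in V_1'$ and $u_1\in\mathbb V_1$.

These are sections of $\mathscr E_1$ with distinct simple zeros. Their ratio $\vartheta=u_1/a$ satisfies $\vartheta\vartheta^*=\xi(u_1)/\xi(a)$, so $*$ interchanges the two zeros. By Skolem–Noether, the division algebra $\mathrm{End}(\mathscr E_1)$ therefore contains a $*$-semilinear element $\theta$ with $\theta a=u_1$. Then $\theta u_1=\vartheta^*u_1$, and so $\theta^2=\xi(u_1)/\xi(a)$. Thus $E_1\oplus E_1\theta$ is a quaternion division algebra. Hence $\theta^2$ is not a norm, and $V_1'=V_1$.

On the universal cover of $\mathsf G^\circ$, put $\tilde\nu((y_i))=\lim p^{i[E_1:\mathbb Q_p]}v(y_i)$. The quaternion algebra scales $\tilde\nu$ by $|\mathrm{Nrd}|^{-1}$. Since a non-norm is not congruent to $1$,
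$$\tilde\nu(u_1-a)=|1-\theta^2|^{-1}\tilde\nu(a)=\mathrm{const}\cdot\min(\nu(u_1),\nu(a)).$$

The Weierstrass factorization of $[p^i]$ shows that $v(y_0)$ is the average of $\tilde\nu$ over the coset of $(y_i)$ modulo $L\cap V_1$. So $v_{\mathsf G}$ is a constant multiple of $G_x$. The constant is $1$: for small $u$, multiplication by $p$ adds $v(p)$ to both functions, by (5.2.1).

*Step 3: a map to $\mathsf G$.* Let $\mathsf e\in\mathfrak M^+$ generate $\mathfrak M^+/\mathfrak M$, and let $\bar{\mathsf e}\in\bar M^+$ be its image. Let $\Lambda_{\mathsf e}\subset\mathbb V$ be the smallest $\mathbb Z_p$-submodule with $\bar{\mathsf e}\in\Lambda_{\mathsf e}\otimes W(\bar k)$.

The equation $(1-\varphi)b=[z]\bar{\mathsf e}$ defines a $\Lambda_{\mathsf e}$-torsor $\mathrm{Spec}\,\bar R$ over the perfect $z$-line. By minimality, each of its quotients of order $p$ has the form $b-b^p=cz$ with $c\neq0$. So $\bar R$ is a domain. Let $S$ be the affinoid perfectoid space with ring of integers $\bar R\,\widehat\otimes\,O_C^\flat$. Let $\mathbb D\subset S$ be the residue disc at $z=b=0$.

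On $\mathsf Y_{S,[r,\infty]}$, the difference $\mathsf e-\bar{\mathsf e}$ is divisible by $\mathsf t$. Hence
$$m_{\rm cr}=b+\sum_{i\ge0}\varphi^i\big([z](\mathsf e-\bar{\mathsf e})\big)$$
converges, and it solves $(1-\varphi)m=[z]\mathsf e$. Over $\mathbb D$ it equals $\sum_{i\ge0}\varphi^i([z]\mathsf e)$.

On $\mathsf Y_{S,[0,r]}$ the same equation has a solution $m_{\rm et}$ pro-étale locally, unique modulo $L$. This is Artin–Schreier theory for the integral Robba ring [KL]. The equation extends $m_{\rm cr}$ to a section of $M^+$ on $[r/p,r]$, and $m_{\rm et}-m_{\rm cr}$ is then a section of $\mathscr E$. We obtain a morphism $\jmath$ from $S$ to the generic fiber of $\mathsf G^\circ$. At the points with $z=0$ it takes the values $-b$, for $b\in\Lambda_{\mathsf e}$.

Suppose that $\jmath(z)=u$ modulo $L$, with $z\in\mathbb D$ and $u\in\mathbb V$. Then $u+m_{\rm cr}$ and a suitable $m_{\rm et}$ glue to a section over $\mathsf Y_{[0,\infty]}$, that is, to an element of $M$. In particular $u\in\bar M$.

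If $u=0$ and $z\ne0$, this element is $[z]m'$ with $m'\in M$, and $m'-[z^{p-1}]\varphi m'=\mathsf e$. This is impossible modulo $M$. So $\jmath$ has no zero on $\mathbb D\smallsetminus\{0\}$, even after enlarging $C$.

Near the origin, $\log\jmath(z)=-z^\sharp\mathsf e+O(z^{\sharp p})$. The Newton polygon now gives
$$v_{\mathsf G}(\jmath(z))=v(z)+c\quad(z\in\mathbb D),\qquad\jmath(\mathbb D)=\{v_{\mathsf G}>c\}.$$
Here $c$ is the valuation of $\mathsf e$ in $\mathrm{Lie}\,\mathsf G$, which does not depend on the generator $\mathsf e$.

Since $\bar R$ is a domain, a function on $S$ has the same supremum on $\mathbb D$ as on $S$. Therefore $c>0$, and $v_{\mathsf G}\ge c$ on $\Lambda_{\mathsf e}$. As the possible $\mathsf e$ generate $\mathfrak M^+$, we get
$$\bar M^+\subset\{u\in\mathbb V:G_x(u)\ge c\}\otimes W(\bar k).\tag{5.2.3}$$

*Step 4: comparison with $\mathrm{val}_x$.* Let $u\in\mathbb V\cap\bar M$ with $u_1\ne0$, and choose $a$ maximal in (5.2.2). Write $(1-\varphi)\tilde u=\mathsf t^a\mathsf e$. Then $\mathsf e$ generates $\mathfrak M^+/\mathfrak M$. Otherwise, changing $\tilde u$ by an element of $\mathsf t^a\mathfrak M$ would increase $a$.

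For this $\mathsf e$ and $z=(\pi_K^\flat)^a$ we may take $m_{\rm et}=\tilde u$, and then $\jmath(z)=u$. So $G_x(u)=\mathrm{val}_x(u)+c$. Conversely, $G_x(u)>c$ implies $u\in\bar M$, by Step 3. Therefore
$$\mathrm{val}_x=\max(G_x-c,0),\qquad\mathbb V\cap\bar M=\{G_x>c\}.\tag{5.2.4}$$

*Step 5: the constant $c$.* For $\rho>0$ put
$$G_\rho(u)=\mathbf 1_{\nu(u_1)\ge\rho}\int_{\nu(a)\ge\rho}\mathbf 1_L(a,u^1)\,da .$$
This is a multiple of the characteristic function of a lattice $\Lambda_\rho\subset\mathbb V$, and $G_x=\kappa\int_0^\infty G_\rho\,d\rho$.

Let $q_1$ be the residue cardinality of $E_{0,1}$. If $E_1/E_{0,1}$ is ramified, $\nu$ takes all values in $q_1^{\mathbb Z}$ on both lines. If it is unramified, $\nu$ takes the even powers on one line and the odd powers on the other. For $q_1^{j-1}<\rho<q_1^j$, the dual of the ball $\{\nu\ge\rho\}$ is $\{\nu\ge1/\rho\}$, and the two balls have volumes with product $q_1^{1-2j}$. Since $L$ is self-dual, $\mathcal FG_\rho=q_1^{1-2j}G_{1/\rho}$. Consequently
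$$\Lambda_\rho^\#=\Lambda_{1/\rho}\quad(\rho\notin q_1^{\mathbb Z}),\qquad\mathcal F\int_1^\infty G_\rho\,d\rho=\int_0^1G_\rho\,d\rho .\tag{5.2.5}$$

Write $c=\kappa\int_{L\cap V_1}\min(\rho_0,\nu(a))\,da$. Then $\{G_x\ge c\}=\Lambda_{\rho_0}$, and (5.2.4) reads $\mathrm{val}_x=\kappa\int_{\rho_0}^\infty G_\rho\,d\rho$.

By (5.2.3), $\Lambda_{\rho_0}$ is not integral, so $\rho_0\le1$. If $\rho_0<1$, choose $\rho\in(\rho_0,1)$ outside $q_1^{\mathbb Z}$. Then $\Lambda_\rho$ is integral by (5.2.4), and it contains its dual. This is impossible in the nonsplit space $\mathbb V$. Hence $\rho_0=1$, and both formulas follow, the second from (5.2.5). ∎

## 6. Intersection numbers

### 6.1. Cycles attached to kernels

Dimensions of formal schemes are Krull dimensions of their coordinate rings.

Let $Z$ be regularly embedded of codimension $c$, with ideal $I$, and let $\mathcal G$ be coherent. The class of $\mathcal G\otimes^{\mathbb L}\mathcal O_Z$ is the restriction of $\mathrm{gr}_I\mathcal G$ to the zero section of the normal bundle. This is specialization to the normal cone [Fu], which needs no global algebraization. It gives the following principle.

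**(S)** Let $\mathcal G$ be a bounded coherent complex whose support has dimension at most $c$ and meets $Z$ in a proper scheme. Then $\chi(\mathcal G\otimes^{\mathbb L}\mathcal O_Z)$ depends only on the multiplicities of $\mathcal G$ along the $c$-dimensional components.

Let $\mathcal I_a\subset\mathcal N\times\mathcal N$ be the locus where $\pi^a$ times the quasi-isogeny between the two universal groups lifts. It is proper over both factors. For $u\ne0$, put
$$\mathcal I_a(u)=\mathcal I_a\cap\big(\mathcal Y(\pi^au)\times\mathcal N\big).$$

**Lemma 6.1.1.** *The special fiber of $\mathcal I_a(u)$ has dimension at most $N-2$.*

*Proof.* Consider an irreducible component of the spectrum of a complete local ring. Suppose first that its generic point is basic. An isoclinic $p$-divisible group over a complete normal local domain with residue field $\bar k$ is isogenous to a constant one [OZ]. By (G2), the component lies in $\mathcal N_{\rm red}\times\mathcal N_{\rm red}$, which has dimension $N-2$.

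Now suppose that the generic point is not basic. Our datum is fully Hodge–Newton decomposable, so its non-basic affine Deligne–Lusztig varieties have dimension zero [GHN]. The component is therefore generically finite over its image in the special fiber of $\mathcal Y(\pi^au)$. That special fiber has dimension $N-2$ by (G1). ∎

A kernel $\Phi$ defines the locally constant function $\Phi(L_x,L_{x'},u)$ on the generic fiber of $\mathcal I_a(u)$, for $a$ large. A *representative* of $(u,\Phi)$ is a linear combination of bounded coherent complexes, supported on some $\mathcal I_a(u)$, with these generic multiplicities. Zariski closures provide one. Put $\Gamma_g=\{(x,g^{-1}x)\}$. For a triple $(\mathbb V,g,u)$ and a representative $\mathcal G$, define
$$\mathrm{Int}(g,u;\Phi)=\chi\big(\mathcal G\otimes^{\mathbb L}\mathcal O_{\Gamma_g}\big).$$
This is finite by (G2). By (S) and Lemma 6.1.1, *it is independent of the representative*. Translating by $1\times r$ gives, for every quasi-reflection $r$,
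$$\mathrm{Int}(gr,u;\Phi)=\mathrm{Int}(g,u;\Phi^r).\tag{6.1.1}$$

### 6.2. Local modularity

**Proposition 6.2.1.** *Let $\Phi=\sum_\Lambda c(L,L',\Lambda)\mathbf 1_\Lambda(u)$. Assume that $c$ is invariant and supported on finitely many orbits, with $\Lambda$ integral. Then, for a fixed separable characteristic polynomial,*
$$\mathrm{Int}(\mathcal F\Phi)-\mathsf w\,\mathrm{Int}(\Phi)=\mathsf H\,\mathrm O(\mathcal F\Phi)$$
*on the nonsplit triples. Both intersection functions are locally constant and lie in $L^2(E_0)$.*

*Proof.* We may assume that $c$ is the characteristic function of one orbit. Let $U$ be a copy of the split space with its form negated, and let $\Lambda_U\subset U$ be a copy of $\Lambda$. Let $d\ge1$ be the number of self-dual lattices $\tilde L\subset V\oplus U$ with $\tilde L\cap V=\Lambda$ and $\tilde L\cap U=\Lambda_U$. For each of them,
$$\mathbf 1_{\tilde L}(u,0)=\mathbf 1_\Lambda(u),\qquad\int_U\mathbf 1_{\tilde L}(u,u')\,du'=\mathcal F\mathbf 1_\Lambda(u).$$

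Embed $\mathcal N$ in the RZ space $\tilde{\mathcal N}$ of $\mathbb V\oplus U$, using a self-dual lattice of $U$. Let $\mathcal T\subset\mathcal N\times\mathcal N\times\tilde{\mathcal N}$ be the Zariski closure of the locus of all such $(L,L',\tilde L)$. It has dimension $N$. Put $z=\mathcal O_{\mathcal T}\otimes^{\mathbb L}\mathcal O_{\Gamma_g\times\tilde{\mathcal N}}$. By the independence of representatives,
$$d\cdot\mathrm{Int}(\Phi)=z\cdot\mathcal Y(u,0),\qquad d\cdot\mathrm{Int}(\mathcal F\Phi)=\int_Uz\cdot\mathcal Y(u,u')\,du' .$$

On the support of $z$, the group $X$ has complex multiplication by an order in $E$. In characteristic $p$ its slopes are therefore constant. As in Lemma 6.1.1, the special fiber of this support is a scheme. Its generic fiber is discrete.

By (G2), the norm one torus of $E$ has finitely many orbits on the components. Indeed, up to this torus there are only finitely many lattices as in (G2) which are stable under a given order. Choose a discrete cocompact subgroup of the torus acting freely, and specialize to the normal cone on the quotient. Modulo points, $z$ becomes the sum of the translates of finitely many horizontal curves and projective vertical curves. Averaging over the torus expresses their contributions as orbital integrals. With (G3) and Theorem 5.2.1, this proves the last assertion.

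Recall that $\mathsf w=-\mathcal F$ on $\mathbb V$. A curve with intersection function $I$ on $\mathbb V\oplus U$ thus contributes $d^{-1}\int_U(I+\mathcal FI)\,du'$ to the left side of the formula. By (G3), vertical curves contribute zero.

The fixed periods of $g$ are its eigenlines, and they are simple fixed points. An eigenline is admissible exactly when it belongs to a factor $E_i$ which is a field. Each such factor has $[E_i:F]$ eigenlines. Above each of them lie all configurations $(L,g^{-1}L,\tilde L)$ in the space obtained from $\mathbb V$ by replacing the $i$-th hermitian line by the other line $V_i$. By Theorem 5.2.1, their total contribution is
$$[E_i:F]\,\kappa\int_{V_i}\mathrm O\big(g,(a,u^i);\mathcal F\Phi\big)\min(\nu(u_i),\nu(a))\,da .$$
Use (5.2.1), and substitute $t=\xi(a)/\xi(u_i)$. The result is $H_i\mathrm O(\mathcal F\Phi)$ multiplied by
$$[E_i:F]\,e(E_i/F)^{-1}e(E_i/E_{0,i})=2f_i .$$
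Summing over $i$ gives the formula. ∎

## 7. Proof of Theorems 1.2.2 and 1.3.1

### 7.1. The semi-Lie version

**Theorem 7.1.1.** *For every $f'$, every $j$ and every nonsplit triple,*
$$\partial A_j=-\mathrm{Int}(\Phi_j*f)\log q,\qquad\partial B_j=-\mathrm{Int}(\Psi_j*f)\log q .$$

*Proof.* Let $D_j^A$ and $D_j^B$ be the differences of the two sides, extended by zero to split triples. By Lemma 3.1.2 and Propositions 4.3.1(ii) and 6.2.1, the terms involving $\mathsf H$ cancel. Thus $\mathsf wD_j^A=q^{-j}D_j^B$.

We use induction on $j$, starting from $D_{-1}^A=0$. The function $D_j^B$ is supported on $h(u)\in\pi_0^{-1}O_0$. If $e=\pi u$ has unit length, then Lemma 2.2.1(ii), Proposition 4.3.1(iii) and (6.1.1) give
$$D_j^B(g,u)=D_{j-1}^A(gr_e,e)=0 .$$
So both $D_j^A$ and $\mathsf wD_j^A$ are supported on $h(u)\in O_0$. Hence $D_j^A$ is fixed by $\mathsf n(O_0)$ and $\mathsf n^-(O_0)$, and therefore by $\mathrm{SL}_2(O_0)$.

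It is invariant under moves by Lemma 2.2.1(i), Proposition 4.3.1(i) and (6.1.1). On its support a fixed multiple $\pi^ag$ preserves a lattice or a Dieudonné module, so the characteristic polynomials are bounded. Since $D_j^A$ vanishes on split triples, Theorem 3.2.1 gives $D_j^A=0$.

Then $D_j^B=0$ for separable characteristic polynomials. A move with $\lambda\in\pi_0O_0$ gives $D_j^B=0$ in general. ∎

### 7.2. Proof of Theorem 1.2.2

We may assume that the element of $G_{W_1}$ is $(1,\tilde g)$. The intersection number is the trace of a cyclic composition of correspondences. By the projection formula we may compute it on $\mathcal N\times\mathcal N$. The factors $C^s$ in §2 do not affect derivatives, since the values at $s=0$ vanish.

Let $n$ be odd. Then $\Delta=\mathcal Y(e)$ is a double cover of $\mathcal N_n^{[n-1]}$, by Yao's theorem [LRZ, Thm. 1.5.1(ii)]. Pull $\mathbb T_\phi$ back to $\mathcal Y(e)\times\mathcal Y(e)$ and compose it with $\mathbb T_f$. This gives a representative of $(e,\Phi*f)$, where $\Phi(\cdot,\cdot,e)=\phi$. The intersection number is therefore $\mathrm{Int}(\tilde g,e;\Phi*f)$. Apply Proposition 4.3.1(iii), Theorem 7.1.1 and (2.3.2).

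Let $n$ be even, and use (2.4.1). Take the derived restriction of $(1\times\tilde g)^*\mathbb T_\phi$ to $\mathcal N\times\mathcal N$, and translate it by $1\times g^{-1}$. On its support a fixed multiple of $u$ lifts, and hence so does a fixed multiple of $r^{-1}$. So it is supported on some $\mathcal I_a(u)$.

On the generic fiber the restriction is the transversal intersection of the hyperplanes defined by $e$ and $\tilde ge$. By Lemma 2.4.1, its multiplicities are zero if $d\notin O$, and they are given by $\Psi_\phi$ if $1+d\in O^\times$. After composing with $\mathbb T_f$, the intersection number is $0$ in the first case and $\mathrm{Int}(g,u;\Psi_\phi*f)$ in the second. Apply Theorem 7.1.1 and Lemma 2.4.1(i). ∎

### 7.3. Rows 1, 2, 3, 6 and 8

In every row of the table, both $\varphi$ and $f\otimes\phi$ have as orbital integral the intersection number in the lattice model [LRZ, §§8.3, 9.7, 10.2, 11.2]. The assertion on transfer therefore follows from Theorem 1.2.1.

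In rows 1, 2, 3 and 8, the space $\mathcal N$ is a factor of the ambient space. In row 6, the map from the cycle to $\mathcal N_{n+1}^{[n]}$ factors through $\mathcal N$. Compose the cycle with its transpose, or with that of its translate, along the other factor. The ambient spaces are regular, so the result is a bounded coherent complex.

The argument of §7.2 applies to this complex. It used only that the support lies in an isogeny locus and that the generic multiplicities are given by $f\otimes\phi$. Passing to a splitting model or to a flat closure changes neither property. This proves Theorem 1.3.1 for these rows.

### 7.4. Row 5

Here $N=n+1$. Put $\mathcal Y=\mathcal Y(e)$ and $\mathcal S=\mathcal N_N^{[t],\rm spl}$.

**Lemma 7.4.1.** *The pullback $\widetilde{\mathcal M}_n^{[t]}$ of $\mathcal Y$ to $\mathcal N_N^{[N,t]}$ is flat.*

*Proof.* It is a Cartier divisor on a normal formal scheme [PZ], so it has no embedded components. It remains to exclude vertical components of dimension $N-1$. The non-basic ones are excluded as in Lemma 6.1.1.

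The elements of maximal length $N-1$ in the admissible set are translations. Our group is residually split, so they are $\sigma$-straight and non-basic. Their Iwahori double cosets therefore miss the basic class [He, Thm. 3.5]. Hence the basic locus has dimension at most $N-2$. ∎

Let $\mathcal C\subset\mathcal N\times\mathcal S$ be the flat closure of the base change of $\mathcal N_N^{[N,t]}$, and let $Z'$ be the pullback of $\mathcal Y$ to $\mathcal C$. Its flat closure is $Z=\widetilde{\mathcal M}_n^{[t],\rm spl}$. Let $\mathcal V$ be the $\pi$-power torsion of $\mathcal O_{Z'}$. By Lemma 7.4.1, $\mathcal V$ is supported over the worst points.

Take intersections in $\mathcal Y\times\mathcal S$. The projection formula and §6.1 give
$$\langle Z',\tilde gZ'\rangle=\mathrm{Int}(\tilde g,e;\Phi_0*f),\qquad\langle\mathcal V,\tilde gZ'\rangle=\langle Z',\tilde g\mathcal V\rangle=0 .$$
The mixed terms vanish because the composite of $\mathcal V$ with the transpose of $\mathcal C$ represents the zero kernel. Hence
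$$\langle Z,\tilde gZ\rangle=\mathrm{Int}(\tilde g,e;\Phi_0*f)+\langle\mathcal V,\tilde g\mathcal V\rangle.\tag{7.4.1}$$

By (G2), the fiber over a worst point has image of dimension $(N-t)/2-1$ in $\mathcal N$. So the last term of (7.4.1) is the intersection of the diagonal of $\mathcal Y\times\mathcal Y$ with a complex supported in dimension at most $N-t-2$. The diagonal has codimension $N-2$. By (S), this term vanishes for $t>0$.

For $t=0$, write $\mathcal V=\bigoplus\mathcal V_\Lambda$, indexed by finitely many $\mathrm U(W_1^\flat)$-orbits of worst points. Each $\mathcal V_\Lambda$ is supported on a projective scheme and is fixed by an open subgroup of $G_{W_1}(F_0)$. So the functions $g\mapsto\langle\mathcal V_\Lambda,g\mathcal V_{\Lambda'}\rangle$ lie in $C_c^\infty(G_{W_1})$, and their sum over $\Lambda,\Lambda'$ is an orbital integral.

Finally, the deck involution of $\mathcal Y\to\mathcal N_n^{[n-1]}$ is $r_e$. The intersection number in $\mathcal N_n^{[n-1]}\times\mathcal S$ is thus the sum of (7.4.1) for $\tilde g$ and for $\tilde gr_e$. By (6.1.1), the two main terms add up to the intersection number of Theorem 1.2.2 with $\phi=\mathbf 1_{K_n}$.

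For $t=0$, the remaining orbital integral can be absorbed into the test function without changing its transfer, by smooth transfer [Z14] and [RSZ1, Lem. 5.13]. This completes the proof of Theorem 1.3.1. ∎
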